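# The Anderson model with dilute dephasing: diffusion in two and more dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider a quantum particle on $\mathbb Z^d$, $d\ge2$, in a bounded ergodic potential, with dephasing noise attached only to a Bernoulli random set of sites of density $p$. Models of this type are known to be diffusive when the noise acts everywhere. In one dimension, numerical studies at small $p$ show subdiffusion caused by rare noise-free regions, and the theory of such Griffiths effects predicts that this phase disappears in higher dimensions. We prove the prediction for every $p>0$, every noise strength and every bounded ergodic potential. The position satisfies a central limit theorem with a finite, non-degenerate diffusion matrix for almost every realization of the disorder, and all its moments scale diffusively. The diffusion matrix is at least $\exp(-Cp^{-1/d})$, and this order is sharp at strong disorder. The proof combines a renewal equation with a new unique continuation inequality from random sparse sets.

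## 1 Introduction

We consider a lattice Schrödinger operator in which each site, independently and with probability $p$, is coupled to a source of dephasing noise. This *random dephasing model* was introduced by Taylor and Scardicchio [23] to describe thermal inclusions in an insulator (our $p$ is their $1-p$). Their numerical study of the chain shows a transition from diffusion to subdiffusion as the density of noisy sites is lowered. The same behaviour is found in [24], also for quasiperiodic potentials.

The accepted explanation is that long noise-free stretches act as bottlenecks. This Griffiths mechanism was proposed in [1] for systems close to many-body localization, and it leads to rigorous subdiffusive bounds for Hamiltonian chains with sparse interactions [8]. For $d\ge2$ the insulating regions can be bypassed, and the same picture predicts normal diffusion [2, 14]. The prediction has been questioned on the basis of simulations of interacting systems, see [17]. We are not aware of a proof of it in the random dephasing model for any $p<1$.

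The rigorous theory of diffusion induced by noise concerns noise which acts throughout the lattice. Without a static potential, white noise was treated in [21] and Markovian potentials in [15]. Static disorder was included by Schenker [22] and, for Lindblad equations, by Fröhlich and Schenker [12]. These two works prove diffusion after averaging over the disorder. They rely on a uniform non-degeneracy of the noise, which gives a gap for the dissipation of coherences. For $p<1$ there is no such gap, since a coherence between two noise-free sites is not damped at all.

Our aim is to prove diffusion for all $p>0$ and $d\ge2$. In Section 2 we write the dynamics as a sequence of coherent flights between noisy sites. This uses a Duhamel formula whose diagonal is a closed renewal equation, as was done for harmonic chains with velocity flips in [18, 19]. There translation invariance makes the damped propagator explicit. Here it is a random non-self-adjoint evolution, and one has to exclude waves which travel far, or survive forever, by avoiding the noisy sites.

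This is done in the first part of the paper, Section 3. The main tool is an inequality which bounds any solution of the lattice equation by its values on a Bernoulli set. It starts from the classical fact that two boundary layers determine a solution in a cube [5, 6]. Probabilistic unique continuation estimates are known for the Anderson–Bernoulli model [9, 16], and nested spaces of solutions are used in [13] to study supports of eigenfunctions. Those results draw on the randomness of the potential, whereas ours holds for each fixed potential. Once the flights are controlled, we embed them in a conductance model covered by the invariance principle of Biskup, Chen, Kumagai and Wang [4].

In the second part, Section 4, we estimate the diffusion matrix as $p\to0$ by percolation arguments of the kind used for Mott's law [10, 11]. Section 5 discusses the role of the dimension and the limits of the results. Two Appendices contain auxiliary estimates.

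## 2 Evolution of the density matrix in the random dephasing model

We write $B_r=\{x\in\mathbb Z^d:|x|_\infty\le r\}$, and $x\sim y$ for nearest neighbours. The standard basis of $\ell^2(\mathbb Z^d)$ is $(\delta_x)$, and $X(x,y)=\langle\delta_x,X\delta_y\rangle$. The Hamiltonian is
$$H=A+V,\qquad (A\psi)(x)=\sum_{y\sim x}\psi(y),$$
where $V$ is real and $|V|\le W$. Let $S\subset\mathbb Z^d$ be the set of noisy sites, $P_s$ the projection onto $\delta_s$, and $P=\sum_{s\in S}P_s$. For $\gamma>0$ the density matrix evolves by
$$\partial_t\rho_t=-i[H,\rho_t]+\gamma\sum_{s\in S}\big(2P_s\rho_tP_s-P_s\rho_t-\rho_tP_s\big).\tag{2.1}$$
The generator is bounded on the trace class, and the evolution preserves positivity and the trace.

We set $K=H-i\gamma P$, $U_t=e^{-itK}$ and $\kappa=2d+W+\gamma\ge\|K\|$. Since $K$ is a symmetric matrix with imaginary part $-\gamma P$,
$$U_t(x,y)=U_t(y,x),\qquad \partial_t\|U_t\psi\|^2=-2\gamma\|PU_t\psi\|^2.\tag{2.2}$$
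Treating the terms $P_s\rho_tP_s$ in (2.1) as a source gives
$$\rho_t=U_t\rho_0U_t^*+2\gamma\int_0^t du\sum_{s\in S}\rho_u(s,s)\,U_{t-u}P_sU_{t-u}^*.\tag{2.3}$$
Thus the occupations of the noisy sites solve a renewal equation, and they determine the rest of $\rho_t$.

Let us say that a *flight* from $x$ lands at $s\in S$ at time $t$ with probability density $2\gamma|U_t(s,x)|^2$. By (2.2), it lasts longer than $t$ with probability $\|U_t\delta_x\|^2$. Its landing distribution is
$$w(x,s)=2\gamma\,1_S(s)\int_0^\infty|U_t(s,x)|^2dt,\qquad \sum_sw(x,s)=1-\lim_{t\to\infty}\|U_t\delta_x\|^2,\tag{2.4}$$
and $w$ is symmetric on $S\times S$.

For $s\in S$, let $\mathbf P^s$ and $\mathbf E^s$ refer to a sequence of successive flights with landing points $Y_k$ and landing times $T_k$, where $Y_0=s$ and $T_0=0$. Put $N_t=\max\{k:T_k\le t\}$. Given the flights, let $X_t$ have the law proportional to $|U_{t-T_{N_t}}(\cdot,Y_{N_t})|^2$. Then
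$$\mathbf P^s(X_t=x)=\mathbf E^s\sum_{k\ge0}1(T_k\le t)\,|U_{t-T_k}(x,Y_k)|^2.\tag{2.5}$$
Iterating (2.3), we find for $\rho_0=|\psi\rangle\langle\psi|$
$$\rho_t(x,x)=|(U_t\psi)(x)|^2+\sum_{s\in S}\int_0^t du\;2\gamma|(U_u\psi)(s)|^2\,\mathbf P^s(X_{t-u}=x).\tag{2.6}$$
By (2.2), $\|U_t\delta_s\|^2\ge e^{-2\gamma t}$. Hence $\mathbf E^se^{-2\gamma T_k}\le2^{-k}$ and
$$\mathbf P^s(T_k\le t)\le e^{2\gamma t}2^{-k}.\tag{2.7}$$

We also need the resolvent $G(z)=(K-z)^{-1}=i\int_0^\infty e^{izt}U_t\,dt$ for $z=E+i\eta$, $\eta>0$. It satisfies $\|G(z)\|\le1/\eta$. Plancherel's theorem and (2.2) give
$$\int_{\mathbb R}\|PG(E+i\eta)\varphi\|^2dE\le\frac\pi\gamma\|\varphi\|^2.\tag{2.8}$$
If $\varphi$ vanishes on $B_r$, then $(K^k\varphi)(0)=0$ for $k\le r$, and the Neumann series yields
$$|(G(E+i\eta)\varphi)(0)|\le2^{1-r}\kappa E^{-2}\|\varphi\|,\qquad|E|\ge2\kappa.\tag{2.9}$$

## 3 Diffusion at an arbitrary density of noise

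### 3.1 The main result

**Assumption 3.1.**

1. *(dimension)* $d\ge2$.
2. *(potential)* $V$ is a stationary ergodic random field on $\mathbb Z^d$ with $|V|\le W$.
3. *(noise)* $\gamma>0$, and each site belongs to $S$ with probability $p\in(0,1]$, independently of the other sites and of $V$.

This covers the Anderson model with any bounded single-site law, quasiperiodic potentials with a random phase, and $V=0$. The law and expectation of $\omega=(V,S)$ are denoted by $\mathbb P$ and $\mathbb E$. Since the law of $S$ is mixing, $\mathbb P$ is ergodic under the translations $\theta_x$.

**Theorem 3.2.** *Under Assumption 3.1 there is a deterministic, positive definite $d\times d$ matrix $D$ with the following properties, where $\nu$ is the centred Gaussian law with covariance $2D$.*

*(i) For $\mathbb P$-almost every $\omega$, every initial density matrix $\rho_0$ and every bounded continuous $f$,*
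$$\lim_{t\to\infty}\sum_xf(x/\sqrt t)\,\rho_t(x,x)=\int f\,d\nu.\tag{3.1}$$

*(ii) If $\rho_0$ is deterministic and finitely supported, then (3.1) holds in $L^1(\mathbb P)$ for every continuous $f$ of polynomial growth. In particular,*
$$\lim_{t\to\infty}\mathbb E\,\Big|\frac1t\sum_x|x|^2\rho_t(x,x)-2\operatorname{Tr}D\Big|=0.$$

No information about the spectral type of $H$ is needed. The theorem excludes subdiffusion when $H$ is localized, and it excludes superdiffusion when $H$ is ballistic.

### 3.2 Proof of Theorem 3.2

In this subsection $c,C>0$, and the constants implied by $\lesssim$, may depend on $d,W,\gamma,p$ and on the order of a moment. They may change from line to line.

#### 3.2.1 Unique continuation from the noisy sites

**Lemma 3.3.** *Let $v:\mathbb Z^d\to\mathbb C$ be deterministic with $|v|\le b$, and let $L=A+v$. There is $C_0=C_0(d,b)$ such that, for each $n\ge1$, with probability at least $1-|B_{2n}|(1-p)^{\lfloor n/2\rfloor}$ every function $\psi$ satisfies*
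$$\max_{B_n}|\psi|\le e^{C_0n^2}\Big(\max_{S\cap B_{2n}}|\psi|+\max_{B_{2n}}|L\psi|\Big).\tag{3.2}$$

*Proof.* Put $\Gamma=2d+b$. If $x-e_1\in B_{r-1}$, the identity
$$\psi(x)=(L\psi)(x-e_1)-v(x-e_1)\psi(x-e_1)-\sum_{y\sim x-e_1,\ y\ne x}\psi(y)$$
expresses $\psi(x)$ through $L\psi$ and values of $\psi$ at points of $B_r$ with a smaller first coordinate. Induction on $x_1$ gives two facts.

(a) If $L\psi=0$ on $B_{r-1}$, then $\max_{B_r}|\psi|\le\Gamma^{2r}\max_{B_r\setminus B_{r-2}}|\psi|$.

(b) For any $f$ there is $g$ with $Lg=f$ on $B_{r-1}$ and $\max_{B_r}|g|\le\Gamma^{2r}\max_{B_{r-1}}|f|$.

For (b), set $g(x)=0$ when $x-e_1\notin B_{r-1}$ and use the identity elsewhere. By (b), it suffices to prove (3.2) on the space $\mathcal W_0$ of functions on $B_{2n}$ with $L\psi=0$ on $B_{2n-1}$.

Let $r_j=2n-2j$ and $J=\lfloor n/2\rfloor$. We construct spaces $\mathcal W_j$, $j\le J$, of solutions on $B_{r_j}$ which depend only on $S\setminus B_{r_j}$. Suppose that $\mathcal W_j$ is given, with a basis $g_1,\dots,g_k$. By (a), restriction to the shell $B_{r_j}\setminus B_{r_{j+1}}$ is injective on $\mathcal W_j$. Choose, by a fixed rule, points $y_1,\dots,y_k$ of this shell which maximize $|\det(g_i(y_l))|$. The maximum is nonzero.

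Let $f_1,\dots,f_k$ be the basis of $\mathcal W_j$ with $f_i(y_l)=\delta_{il}$. Cramer's rule gives $|f_i|\le1$ on the shell, and then (a) gives $|f_i|\le\Gamma^{4n}$ on $B_{r_j}$. We define
$$\mathcal W_{j+1}=\operatorname{span}\{f_i|_{B_{r_{j+1}}}:y_i\notin S\}.$$
The points $y_i$ were chosen without looking at $S$ in the shell. Therefore $\mathbb E\dim\mathcal W_{j+1}\le(1-p)\mathbb E\dim\mathcal W_j$, and
$$\mathbb P(\mathcal W_J\ne\{0\})\le|B_{2n}|(1-p)^J.$$

Now take $\psi\in\mathcal W_0$ with $|\psi|\le1$ on $S\cap B_{2n}$. We claim that there are $\psi_j\in\mathcal W_j$ with $|\psi-\psi_j|\le M_j$ on $B_{r_j}$, where
$$1+M_j=(1+|B_{2n}|\Gamma^{4n})^j.$$
Start from $\psi_0=\psi$. Given $\psi_j=\sum_i\psi_j(y_i)f_i$, obtain $\psi_{j+1}$ by deleting the terms with $y_i\in S$. Each deleted coefficient has modulus at most $1+M_j$, which proves the claim. If $\mathcal W_J=\{0\}$, then $|\psi|\le M_J\le e^{Cn^2}$ on $B_{r_J}\supset B_n$. Homogeneity gives (3.2). $\square$

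The constant in (3.2) is large. We next use the lemma at a fixed scale, together with conservation of flux, to show that waves are attenuated at an exponential rate.

**Lemma 3.4.** *Fix $V$ and $z$ with $|\operatorname{Re}z|\le2\kappa$ and $0\le\operatorname{Im}z\le1$. Outside an event of probability at most $Ce^{-c\sqrt r}$, every $\psi$ with $(K-z)\psi=0$ on $B_r$ satisfies*
$$|\psi(0)|^2\le Ce^{-cr}\sum_{s\in S\cap B_r}|\psi(s)|^2.\tag{3.3}$$

*Proof.* Partition $\mathbb Z^d$ into blocks $Q_j=(2n+1)j+B_n$, and let $Q_j^+=(2n+1)j+B_{2n}$. Call $j$ *good* if the translate of (3.2) to $Q_j^+$ holds with $v=V-z$. If $j$ is good and $(K-z)\psi=0$ on $Q_j^+$, then $(H-z)\psi=i\gamma P\psi$ there, and so
$$\max_{Q_j}|\psi|^2\le(1+\gamma)^2e^{2C_0n^2}\sum_{s\in S\cap Q_j^+}|\psi(s)|^2.\tag{3.4}$$

Call $i,j$ adjacent if $|i-j|_\infty=1$. Give an adjacent pair the cost $1$ if both are good, and the cost $0$ otherwise. Let $\tau(j)$ be the least cost of a path from $0$ to $j$. In Appendix B we fix $n=n(d,p)$ so that, with probability at least $1-2^{1-N}$,
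$$\tau(j)\ge N/2\quad\text{whenever }|j|_\infty\ge N.\tag{3.5}$$
Take $N=\lfloor r/(2n+1)\rfloor$ and assume (3.5). Set
$$\Lambda_k=\bigcup_{\tau(j)\le k}Q_j,\qquad m_k=\sum_{s\in S\cap\Lambda_k}|\psi(s)|^2.$$
Then $\Lambda_k\subset B_r$ for $k<N/2$.

Let $2\le k<N/2-2$. Multiply the equation by $\bar\psi$, sum over $\Lambda_k$ and take imaginary parts. This gives
$$\gamma m_k\le\sum_{x\in\Lambda_k,\ y\notin\Lambda_k,\ x\sim y}|\psi(x)||\psi(y)|.$$
Each pair $x,y$ in the sum lies in adjacent blocks with $\tau=k$ and $\tau=k+1$. Both blocks must be good, since otherwise their values of $\tau$ would agree. Moreover, both enlarged blocks lie in $\Lambda_{k+2}\setminus\Lambda_{k-2}$, because $\tau$ changes by at most one between adjacent blocks. Thus (3.4) implies
$$\gamma m_{k-2}\le\gamma m_k\le C(m_{k+2}-m_{k-2}),$$
that is, $m_{k-2}\le(1+\gamma/C)^{-1}m_{k+2}$. Iterating, we obtain with probability at least $1-Ce^{-cr}$
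$$1_S(0)|\psi(0)|^2\lesssim e^{-cr}\sum_{s\in S\cap B_r}|\psi(s)|^2.\tag{3.6}$$

Finally, let $n'=\lfloor\varepsilon\sqrt r\rfloor$. Apply Lemma 3.3 at the scale $n'$ around the origin, and apply (3.6) with radius $\lfloor r/2\rfloor$ around every point of $B_{2n'}$. All these estimates hold outside an event of probability $\lesssim e^{-cn'}$. For a small fixed $\varepsilon$, the factor $e^{2C_0n'^2}$ is absorbed by $e^{-cr}$, and (3.3) follows. $\square$

The conditions (3.2) and (3.3) involve finitely many variables and are semialgebraic in them. They are therefore jointly measurable in the energy and the disorder.

#### 3.2.2 Duration and range of a flight

The exceptional events above depend on the energy, so they do not yet exclude long-lived states at random energies. To deal with these, we use that the spectral measures of $H$ do not depend on $S$.

**Lemma 3.5.** *For $t\ge1$ we have $\mathbb E\|U_t\delta_0\|^2\lesssim e^{-c\sqrt{\log t}}$. Consequently, almost surely $U_t\to0$ strongly and $\sum_sw(x,s)=1$ for all $x$. Moreover,*
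$$\mathbb E\Big[1_S(0)\int_0^\infty\|U_t\delta_0\|^2dt\Big]=\frac1{2\gamma}.\tag{3.7}$$

*Proof.* By stationarity and (2.2), the left hand side of (3.7) equals
$$\frac1{2\gamma}\,\mathbb E\sum_sw(0,s)\le\frac1{2\gamma}.$$
Equality will follow from the first assertion.

For a translation covariant random operator $X$, put $\|X\|_2^2=\mathbb E\|X\delta_0\|^2$. By stationarity this norm is invariant under adjoints and transposes. Hence it does not increase when $X$ is multiplied on either side by a covariant contraction. Since $\|U_t\delta_0\|$ decreases in $t$, the preceding bound gives
$$\|PU_t\|_2^2=\|U_tP\|_2^2\le\frac1{2\gamma t}.$$
As $[H,U_t]=i\gamma[P,U_t]$, it follows that $\|[H,U_t]\|_2\lesssim t^{-1/2}$. By Duhamel's formula, $\|[e^{iuH},U_t]\|_2\lesssim|u|t^{-1/2}$ for real $u$.

Fix a smooth $\chi\ge0$, supported in $(-1,1)$, whose integer translates sum to one. For $0<\varepsilon\le1$, set $\chi_j=\chi(H/\varepsilon-j)$. We keep only the $O(1/\varepsilon)$ indices with $|j\varepsilon|\le\kappa+1$, since the other $\chi_j$ vanish. The Fourier representation of $\chi$ gives
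$$\|U_t\chi_jP\|_2\le\|U_tP\|_2+\|[U_t,\chi_j]\|_2\lesssim\varepsilon^{-1}t^{-1/2}.\tag{3.8}$$

Let $n\ge1$ and $M=e^{C_0n^2}$. Call $j$ good if (3.2) holds at the scale $n$ for $v=V-j\varepsilon$. Given $V$, each index is bad with probability $\lesssim e^{-cn}$. Since $0\le\sum_{j\text{ bad}}\chi_j\le1$ and $\chi_j$ depends only on $V$,
$$\mathbb E\Big\|\sum_{j\text{ bad}}\chi_j\delta_0\Big\|^2\le\mathbb E\sum_{j\text{ bad}}\chi_j(0,0)\lesssim e^{-cn}.$$

For the good indices, take a unit vector $\varphi$ and let $\psi_j=\chi_jU_t^*\varphi$. Then
$$\|(H-j\varepsilon)\psi_j\|\le\varepsilon\|\psi_j\|,\qquad|\psi_j(s)|\le\|U_t\chi_j\delta_s\|.$$
Also $\sum_j\|\psi_j\|^2\le1$, so that $\sum_j\|\psi_j\|\lesssim\varepsilon^{-1/2}$. Apply (3.2) to each $\psi_j(0)$, sum over good $j$, and take the supremum over $\varphi$. The result is
$$\Big\|U_t\sum_{j\text{ good}}\chi_j\delta_0\Big\|\lesssim M\varepsilon^{1/2}+M\sum_j\sum_{s\in B_{2n}}\|U_t\chi_jP\delta_s\|.$$
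Together with (3.8), these estimates show that
$$\mathbb E\|U_t\delta_0\|\lesssim e^{-cn}+M\varepsilon^{1/2}+Mn^d\varepsilon^{-2}t^{-1/2}.$$
Choose $\varepsilon=M^{-2}e^{-2n}$ and $n=\lfloor c'\sqrt{\log t}\rfloor$ with $c'$ small. This proves the first assertion, as $\|U_t\delta_0\|\le1$. The others follow from the monotonicity of $\|U_t\delta_x\|$, stationarity and (2.4). $\square$

**Lemma 3.6.** *For all $r\ge1$,*
$$\mathbb E\sum_{s\notin B_r}w(0,s)+\mathbb E\sup_{u\ge0}\sum_{x\notin B_r}|U_u(x,0)|^2\lesssim e^{-cr^{1/4}}.$$

*Proof.* Write $F_r(u)=\sum_{x\notin B_r}|U_u(x,0)|^2$. By the symmetry of $U_u$, its square root is the supremum of $|(U_u\varphi)(0)|$ over unit vectors $\varphi$ vanishing on $B_r$. For such a $\varphi$ and $t\ge1$, the function $\psi_E=G(E+i/t)\varphi$ solves $(K-E-i/t)\psi_E=0$ on $B_r$.

Let $\mathcal B$ be the set of $E\in[-2\kappa,2\kappa]$ at which the conclusion of Lemma 3.4 fails for $z=E+i/t$. It does not depend on $\varphi$, and its Lebesgue measure satisfies $\mathbb E|\mathcal B|\lesssim e^{-c\sqrt r}$. For $u\le t$, Fourier inversion gives
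$$|(U_u\varphi)(0)|\lesssim\int_{\mathbb R}|\psi_E(0)|\,dE\lesssim e^{-cr}+t|\mathcal B|+2^{-r}.$$
Here we used (3.3) and (2.8) on $[-2\kappa,2\kappa]\setminus\mathcal B$, the bound $\|G\|\le t$ on $\mathcal B$, and (2.9) for $|E|\ge2\kappa$. As $F_r\le1$, we conclude that $\mathbb E\sup_{u\le t}F_r(u)\lesssim te^{-c\sqrt r}$.

For $u\ge t$ we have $F_r(u)\le\|U_t\delta_0\|^2$. Furthermore,
$$\sum_{s\notin B_r}w(0,s)\le2\gamma t\sup_{u\le t}F_r(u)+\|U_t\delta_0\|^2.$$
By Lemma 3.5, the quantity to be estimated is thus $\lesssim t^2e^{-c\sqrt r}+e^{-c\sqrt{\log t}}$. It remains to take $t=e^{c\sqrt r/4}$. $\square$

#### 3.2.3 Central limit theorem for the landing points

In Appendix A we prove that, for some $\lambda\in(0,1)$ depending only on $d,W,\gamma$,
$$w(s,s')\ge\lambda^{\max(1,|s-s'|_1)},\qquad s,s'\in S.\tag{3.9}$$

Let $\mathbb P_0=\mathbb P(\cdot\mid0\in S)$. By the symmetry of $w$, the reversal $(\omega,s)\mapsto(\theta_s\omega,-s)$ preserves the probability measure $\mathbb P_0(d\omega)w(0,s)$. Hence the environment $\theta_{Y_k}\omega$ is a stationary reversible Markov chain under $\mathbb P_0\otimes\mathbf P^0$. By (3.9) its invariant functions are translation invariant, so it is ergodic (see [7] for this standard construction). The ergodic theorem and (3.7) now give, almost surely,
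$$T_k/k\to1/(2\gamma p),\qquad N_t/t\to2\gamma p.\tag{3.10}$$

We use the following result, which is Theorem 2.2 of [4].

> Let $d\ge2$, and let $\mathcal C(x,y)=\mathcal C(y,x)\ge0$ be stationary ergodic conductances on $\mathbb Z^d$ with $\mathbb E\,\mathcal C(0,0)<\infty$. Suppose that $\sum_x\mathcal C(0,x)|x|^2\in L^{q_1}$ and $1/\mathcal C(0,x)\in L^{q_2}$ for $x\sim0$, where $q_1,q_2\in(1,\infty)$ and $1/q_1+1/q_2<2/d$. Put $\pi(x)=\sum_y\mathcal C(x,y)$. Then, for almost every environment, the chain $Z_n$ with transition probabilities $\mathcal C(x,y)/\pi(x)$, started at $0$, converges under diffusive scaling to a Brownian motion with a deterministic non-degenerate covariance $\Sigma$.

Since $Y$ lives only on $S$, we first realize it as the trace of such a chain. Let $\ell(x)$ be the $\ell^1$ distance from $x$ to $S$, and define $\beta$ by $2d\sqrt\beta=\lambda/2$. Put
$$a(x,y)=1(x\sim y)\,\beta^{1+\ell(x)+\ell(y)},\qquad\pi_a(x)=\sum_ya(x,y).$$
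Every $x\notin S$ has a neighbour closer to $S$, so $\pi_a(x)\ge\beta^{2\ell(x)}$. Thus, for the walk with conductances $a$, any step from $x\notin S$ which does not decrease $\ell$ has probability at most $\beta$. A path of $m$ steps from $x$ contains at least $(m-\ell(x))/2$ steps which do not decrease $\ell$. Summing over paths shows that this walk hits $S$ almost surely.

For $s,s'\in S$, define
$$\tilde a(s,s')=\sum a(x_0,x_1)\prod_{i=1}^{m-1}\frac{a(x_i,x_{i+1})}{\pi_a(x_i)},$$
where the sum is over paths $s=x_0,\dots,x_m=s'$, $m\ge1$, with no interior point in $S$. Then $\tilde a$ is symmetric and $\sum_{s'}\tilde a(s,s')=\pi_a(s)$. The first factor is at most $\beta$, so each path has weight at most $\beta^{m/2}$. By (3.9),
$$\tilde a(s,s')\le\sum_{m\ge\max(1,|s-s'|_1)}(\lambda/2)^m\le w(s,s').$$

We may therefore define nonnegative conductances by
$$\mathcal C(x,y)=a(x,y)+1_S(x)1_S(y)\big(w(x,y)-\tilde a(x,y)\big).$$
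For these $\pi=1$ on $S$. Starting from $s\in S$, the next visit of $Z$ to $S$ takes place at $s'$ with probability $(w-\tilde a)(s,s')+\tilde a(s,s')=w(s,s')$. Hence we can take $Y_k=Z_{\sigma_k}$, where $\sigma_k$ are the successive times of visits to $S$.

The conductances are covariant functions of $\omega$, and $\mathcal C(0,0)\le1$. By Lemma 3.6 and Jensen's inequality, $\sum_x\mathcal C(0,x)|x|^2$ has moments of all orders. For $x\sim0$,
$$1/\mathcal C(0,x)\le\beta^{-2-2\ell(0)},\qquad\mathbb P(\ell(0)>r)\le e^{-cr^d}.\tag{3.11}$$
Since $d\ge2$, this variable also has moments of all orders, and the quoted theorem applies.

The environment seen from $Z$ is stationary and ergodic under $\pi(0)\mathbb P/\mathbb E\pi(0)$, so $\sigma_k/k\to\mathbb E\pi(0)/p$ almost surely. Set $D=\gamma\,\mathbb E\pi(0)\,\Sigma$. The invariance principle and (3.10) give, for $\mathbb P_0$-almost every $\omega$ and under $\mathbf P^0$,
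$$Y_k/\sqrt k\Rightarrow\mathcal N\big(0,D/(\gamma p)\big),\qquad Y_{N_t}/\sqrt t\Rightarrow\nu.\tag{3.12}$$

#### 3.2.4 Derivation of (3.1)

Let us first estimate the unfinished flight. For $m\ge2$, put
$$q_m(y)=\sup_{u\ge0}\sum_x|x-y|^m|U_u(x,y)|^2.$$
We have $q_m^2\le q_{2m}$, and $\mathbb Eq_{2m}(0)<\infty$ by Lemma 3.6. As in (2.5),
$$\mathbf E^0|X_t-Y_{N_t}|^m\le R_m(t):=\sum_{k\ge0}\mathbf E^0\big[1(T_k\le t)\,q_m(Y_k)\big].$$
Stationarity, the Schwarz inequality and (2.7) give
$$\mathbb E_0R_m(t)\lesssim\sum_{k\ge0}\min(1,e^{\gamma t}2^{-k/2})\lesssim1+t.\tag{3.13}$$
Thus $\sum_j4^{-j}R_4(2^j)<\infty$ almost surely. Since $R_4$ is increasing, $R_4(t)=o(t^2)$. Therefore (3.12) holds with $X_t$ in place of $Y_{N_t}$.

By stationarity, almost surely $X_t/\sqrt t\Rightarrow\nu$ under $\mathbf P^s$ for every $s\in S$. In (2.6), the total mass of the first term tends to zero by Lemma 3.5, and $2\gamma|(U_u\psi)(s)|^2$ is a probability density on $[0,\infty)\times S$. Dominated convergence proves (i) for all pure states. It then follows for all $\rho_0$ by the spectral decomposition.

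For (ii), we use the forward–backward martingale decomposition of [20]. Let $g(s)=\sum_{s'}w(s,s')(s'-s)$ and
$$\xi_j=Y_{j+1}-Y_j-g(Y_j),\qquad\xi_j^*=Y_j-Y_{j+1}-g(Y_{j+1}).$$
Under $\mathbb P_0\otimes\mathbf P^0$ the $\xi_j$ are martingale differences. By reversibility, so are the $\xi_j^*$ when read backwards. We have
$$2Y_k=\sum_{j<k}(\xi_j-\xi_j^*)+g(Y_0)-g(Y_k).\tag{3.14}$$
All the terms have stationary laws with moments of every order. The Burkholder and Doob inequalities then give
$$\mathbb E_0\mathbf E^0\max_{k\le N}|Y_k|^m\lesssim N^{m/2}.\tag{3.15}$$
Splitting according to the dyadic size of $N_t$, and using the Schwarz inequality and (2.7), we obtain $\mathbb E_0\mathbf E^0\max_{k\le N_t}|Y_k|^m\lesssim(1+t)^{m/2}$.

Let $\Phi_t(s)=1_S(s)\sup_{u\le t}\mathbf E^s|X_u-s|^m$. The last estimate and (3.13), both at order $2m$, show that $\mathbb E\Phi_t(s)^2\lesssim(1+t)^m$. For $\rho_0=|\delta_0\rangle\langle\delta_0|$, equation (2.6) yields
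$$\sum_x|x|^m\rho_t(x,x)\le q_m(0)+2^m\sum_sw(0,s)\big(|s|^m+\Phi_t(s)\big).$$
Since $w\le1$, Lemma 3.6 implies $\sum_s(\mathbb Ew(0,s)^2)^{1/2}<\infty$. The expectation of the right hand side is therefore $\lesssim(1+t)^{m/2}$.

A density matrix supported in a finite set $\Lambda$ is at most $\sum_{x\in\Lambda}P_x$, so it obeys the same bound, with a constant depending on $\Lambda$. As $m$ is arbitrary, (ii) follows from (i) by truncating $f$. $\square$

## 4 The diffusion matrix in the dilute limit

### 4.1 Bounds in terms of the density

The distance between neighbouring noisy sites is of order $p^{-1/d}$. The next result shows that tunnelling over this distance always gives a lower bound for $D$, and that it gives the correct order of $\log D$ at strong disorder. In this section the constants do not depend on $p$.

**Theorem 4.1.** *Let Assumption 3.1 hold.*

*(i) There is $C=C(d,W,\gamma)$ such that $D\ge\exp(-Cp^{-1/d})\,I$ for all $p\in(0,1]$.*

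*(ii) Suppose that the $V(x)$ are independent and identically distributed, with*
$$\alpha:=\sup_{\zeta\in\mathbb C}\mathbb E|V(0)-\zeta|^{-1/2}<\frac1{2d}.$$
*Then there is $c>0$ such that $D\le\exp(-cp^{-1/d})\,I$ for all sufficiently small $p$.*

For the uniform law on $[-W,W]$ we have $\alpha=2/\sqrt W$, so (ii) applies when $W>16d^2$.

### 4.2 Proof of Theorem 4.1

Both bounds follow from the usual variational formula for reversible walks [7, 11],
$$\xi\cdot D\xi=\gamma\inf_{f\in L^2(\mathbb P_0)}\mathcal E(f),\qquad\mathcal E(f)=\mathbb E\Big[1_S(0)\sum_sw(0,s)\big(\xi\cdot s+f(\theta_s\omega)-f(\omega)\big)^2\Big].\tag{4.1}$$
Let us check it in our setting. In $L^2(\mathbb P_0(d\omega)w(0,s))$, write $\xi\cdot s=h+h'$. Here $h'$ lies in the closure of the gradients $f(\theta_s\omega)-f(\omega)$, and $h$ is orthogonal to them. Both parts are odd under reversal. Hence $h$ has conditional mean zero, and its sum over $k$ steps is a martingale with variance $k\|h\|^2$.

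For any odd $u$, the decomposition (3.14) bounds the $L^2$ norm of the corresponding sum by $\sqrt k\|u\|+O(1)$. Sums of gradients telescope, so the sum of $h'$ is $o(\sqrt k)$ in $L^2$. Thus
$$k^{-1}\mathbb E_0\mathbf E^0(\xi\cdot Y_k)^2\to\|h\|^2=p^{-1}\inf_f\mathcal E(f).$$
Comparison with (3.12) and (3.15) proves (4.1). Since $\mathcal E$ is continuous on $L^2(\mathbb P_0)$, the infimum may be restricted to bounded $f$.

**The lower bound.** We may assume that $|\xi_1|=|\xi|_\infty=1$. Tile the lattice by cubes of side $L=\lceil(8/p)^{1/d}\rceil$. A cube misses $S$ with probability at most $e^{-8}$. Consider a box of $3N\times N\times1\times\dots\times1$ cubes. By Appendix B, for large $N$ it has, with probability at least $1/2$, at least $N/2$ disjoint crossings in the first direction by cubes which meet $S$. Select one point of $S$ in each of these cubes.

Let $f$ be bounded, and put $\phi(s)=\xi\cdot s+f(\theta_s\omega)$. Along each crossing, $\phi$ changes by at least $(2N-d)L-2\|f\|_\infty$, which exceeds $NL$ for large $N$. The crossings have at most $3N^2$ steps in total. By the Schwarz inequality, the squared increments of $\phi$ sum to at least $N^2L^2/12$. Each step has $w\ge\lambda^{2dL}$ by (3.9). The box contains $3N^2L^d$ sites, so stationarity gives
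$$3N^2L^d\,\mathcal E(f)\ge\lambda^{2dL}N^2L^2/24.$$
Together with (4.1) and $|\xi|^2\le d$, this proves (i).

**The upper bound.** We first apply the fractional moment method of [3] to $K$, with $S$ fixed. Let $\operatorname{Im}z>0$, and let $G_\Lambda$ be the resolvent of the restriction of $K$ to $\Lambda\subset\mathbb Z^d$. Then $G_\Lambda(x,x)=(V(x)-\zeta)^{-1}$ with $\zeta$ independent of $V(x)$. For $y\ne x$,
$$G_\Lambda(x,y)=-G_\Lambda(x,x)\sum_{x'\in\Lambda,\ x'\sim x}G_{\Lambda\setminus\{x\}}(x',y),$$
and the sum does not depend on $V(x)$. Consequently, the finite number $\mu=\sup_{\Lambda,x,y}\mathbb E[|G_\Lambda(x,y)|^{1/2}\mid S]$ satisfies $\mu\le\max(\alpha,2d\alpha\mu)$, and so $\mu\le\alpha$. Iterating the same identity, we obtain
$$\mathbb E\big[|G(z)(x,y)|^{1/2}\,\big|\,S\big]\le\alpha(2d\alpha)^{|x-y|_1}.$$

The inequality $\gamma\|P\psi\|^2\le|\langle\psi,(K-z)\psi\rangle|$ implies $\|PG(z)P\|\le1/\gamma$. For distinct $0,s\in S$, the second moment of $G(z)(0,s)$ therefore also decays exponentially. By Plancherel's theorem,
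$$w(0,s)=\lim_{\eta\downarrow0}\frac\gamma\pi\int_{\mathbb R}|G(E+i\eta)(0,s)|^2dE,$$
and the limit is monotone. Using (2.9) for $|E|\ge2\kappa$, we conclude that
$$\mathbb E[w(0,s)\mid S]\le Ce^{-c|s|}.\tag{4.2}$$

Take $r=\lfloor(2p)^{-1/d}/3\rfloor$, with $p$ so small that $r\ge1$. Then $p|B_r|\le1/2$. Join two points of $S$ if their $\ell^\infty$ distance is at most $r$. Counting self-avoiding paths shows that the cluster of $0$ leaves $B_{kr}$ with $\mathbb P_0$-probability at most $2^{-k}$.

For $|\xi|=1$, let $f$ be the scalar product of $\xi$ with the barycentre of this cluster. Then $f$ depends only on $S$, and $\mathbb E_0f^2\le Cr^2$. Moreover, $\xi\cdot s+f(\theta_s\omega)-f(\omega)=0$ for $s\in S\cap B_r$. By (4.2) and stationarity,
$$\mathcal E(f)\le C\sum_{s\notin B_r}e^{-c|s|}(|s|^2+r^2)\le Ce^{-cr}.$$
This proves (ii). $\square$

## 5 Discussion

Theorem 3.2 shows that the random dephasing model has no subdiffusive phase in dimensions $d\ge2$. The estimates on a single flight, Lemmas 3.3–3.6, do not use the condition on the dimension. It enters through (3.11) and the invariance principle applied there. The tunnelling cost of a noise-free region of radius $r$ is at most exponential in $r$, whereas the probability of the region is exponentially small in $r^d$. These effects compete for $d=1$, which is the origin of the Griffiths picture of [1, 23]. For $d\ge2$ the second one dominates at every $p>0$.

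Let us point out what has not been proved. The density matrix includes an average over the noise, and the almost sure statement in Theorem 3.2 refers to $V$ and $S$. The moments are shown to converge in $L^1(\mathbb P)$, not almost surely. We do not determine the constant in the exponent in Theorem 4.1, and we expect its lower bound to be far from sharp when $H$ has extended states. Finally, the Griffiths picture was proposed for interacting systems, where the inclusions are generated by the dynamics itself. Here they are prescribed, and their independence from the potential is essential in Lemmas 3.3 and 3.5.

## A Proof of the lower bound (3.9)

Let $n=|s-s'|_1$ and $F=\sup_{t\ge0}|U_t(s',s)|$. If $n=0$, then $F=1$. Suppose that $n\ge1$. The entry $K^n(s',s)$ counts the shortest lattice paths from $s$ to $s'$, so it is at least one.

Put $h=1/(8\kappa^2)$ and $\Delta=U_h-1$. Then $\|\Delta\|\le\kappa h$, and
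$$(-ihK)^n=\big(\log(1+\Delta)\big)^n=\sum_{k\ge n}b_k\Delta^k.$$
Here $\sum_k|b_k|2^{-k}\le(\log2)^n\le1$, so $|b_k|\le2^k$. The binomial formula gives $|\Delta^k(s',s)|\le2^kF$. We use this for $k\le2n$, and the norm bound for $k>2n$. Since $2\kappa h\le1/2$,
$$h^n\le\sum_{k\le2n}4^kF+\sum_{k>2n}(2\kappa h)^k\le2\cdot16^nF+(2\kappa h)^{2n}.$$
The last term equals $2^{-n}h^n$. Hence $F\ge\frac14(h/16)^n$.

The function $t\mapsto U_t(s',s)$ has Lipschitz constant at most $\kappa$, so its squared $L^2(0,\infty)$ norm is at least $F^3/(8\kappa)$. Thus $w(s,s')\ge\gamma F^3/(4\kappa)$, which gives (3.9).

## B Two percolation estimates

We first prove (3.5). By Lemma 3.3, a block is bad with probability at most $\varepsilon_n$, where $\varepsilon_n\to0$ at a rate depending only on $d$ and $p$. Blocks whose indices are congruent modulo $2$ have disjoint enlargements, so they are good or bad independently.

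If (3.5) fails, there is a self-avoiding path of $N$ steps from $0$ with cost less than $N/2$. More than $N/4$ of its vertices are bad, and at least $N2^{-d-2}$ of these belong to one congruence class. A union bound over paths and subsets of their vertices bounds the probability by
$$3^{dN}\,2^{N+1}\,\varepsilon_n^{N2^{-d-2}}.$$
For a large fixed $n$, this is at most $2^{1-N}$.

Next consider the $3N\times N$ array of cubes in Section 4.2, and call a cube empty if it misses $S$. Suppose that there are fewer than $N/2$ disjoint crossings by nonempty cubes. By Menger's theorem, all such crossings are destroyed by removing fewer than $N/2$ nonempty cubes. By planar duality, there is then a self-avoiding path joining the two long sides, with diagonal steps allowed, which contains fewer than $N/2$ nonempty cubes. More than $N/2$ of its first $N$ cubes are empty. The probability of this is at most $3N\,8^N2^Ne^{-4N}$, which tends to zero.
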